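\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\E}{\mathbb{E}}
\newcommand{\uE}{\underline{\mathbb{E}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
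\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{The Morse Index, Nullity and Jacobi Fields of Arbitrary\\ Harmonic 2-Spheres in Complex Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Morse index and nullity of every harmonic two-sphere in a complex projective space. For a linearly full map they depend only on the energy, the degree and the position in the harmonic sequence, and every Jacobi field is integrable. For the remaining maps we give a necessary and sufficient condition for all Jacobi fields to be integrable. The method also settles both questions for linearly full harmonic two-spheres in round spheres. In any compact symmetric space, it expresses twice the index plus the nullity by an integral of the Ricci curvature.
\end{abstract}

\section{Introduction}
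\label{sec:introduction}

This paper concerns the second variation of harmonic two-spheres in complex projective spaces. The Morse index $\Ind(\phi)$ and the nullity $\Nul(\phi)$ of a harmonic map $\phi$ count the negative and zero eigenvalues of the Hessian of the energy, with real multiplicity. An element of the kernel is a Jacobi field, and it is \emph{integrable} if it is the velocity of a smooth family of harmonic maps. A nonconstant harmonic two-sphere is a branched minimal immersion whose energy and area indices coincide. If it is immersed, normal projection maps the Jacobi fields onto the normal Jacobi fields with six-dimensional kernel \cite{EM}, so its normal nullity is $\Nul(\phi)-6$.

Eells--Wood showed that all harmonic two-spheres in $\CP^N$ arise from holomorphic curves, and gave lower bounds for their index \cite{EW}, which Oliver improved \cite{Oliver}. Montiel--Urbano computed the index of superminimal immersions in $\CP^2$ and $S^4$ \cite{MU}. Cui--Huang recently found the index and nullity of the constant-curvature minimal spheres in $\CP^N$ by representation theory \cite{CH}; see \cite{BM1,CHY} for homogeneous examples in round spheres and hyperquadrics. For linearly full spheres of area $4\pi d$ in $S^{2m}$, Karpukhin obtained a lower bound for the index \cite{Karpukhin}, and Ball--Madnick proved
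\begin{equation}\label{eq:BM}
 4d(m-2)+m(m+3)\le\Ind\le(m-1)(4d-m),
\end{equation}
together with bounds for the nullity \cite{BM2}. They obtained exact values when certain osculating curves are unbranched.

Lemaire--Wood proved that all Jacobi fields along harmonic two-spheres in $\CP^2$ are integrable, and left the case of $\CP^N$, $N\ge3$, open \cite{LW1}. Cui--Huang proved integrability in the constant-curvature case \cite{CH}. Along some non-full maps into $S^3$ and $S^4$ there are non-integrable Jacobi fields \cite{LW2}. The space of linearly full harmonic spheres of area $4\pi d$ in $S^{2m}$ has pure complex dimension $2d+m^2$ by a theorem of Fern\'andez \cite{Fernandez}.

We treat all harmonic two-spheres in $\CP^N$, with no hypothesis on curvature, ramification or fullness. The Hessian is reduced to a linear map $\delta$ between two finite-dimensional spaces, namely the linearized horizontality condition of a twistor lift. Two ingredients have earlier sources. Writing the Hessian as a difference of squares and removing one of them by solving a first-order equation is the method of \cite{MU,BM2}. Lifting Jacobi fields to the twistor space by first-order isotropy goes back to \cite{LW1,LW2,Karpukhin}. The new step is that every nonzero element of the \emph{cokernel} of $\delta$ produces a Jacobi field which does not lift. For a linearly full map all Jacobi fields lift, so $\delta$ is surjective. This gives the index, the nullity and integrability at once.

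Let $\phi:S^2\to\CP^N$ be a nonconstant harmonic map, and let $\CP^n$ be the smallest projective subspace containing its image. Thus $\phi$ is \emph{linearly full} when $n=N$. The map $\phi$ is the $k$th Gauss transform, $0\le k\le n$, of a linearly full holomorphic curve $f:S^2\to\CP^n$, its \emph{directrix}. Let $d_j$ be the degree of the $j$th associated curve of $f$, with $d_0=\deg f$ and $d_{-1}=d_n=0$. For the metric of holomorphic sectional curvature $1$, the energy of $\phi$ is $4\pi(d_{k-1}+d_k)$ and its degree is $d_k-d_{k-1}$.

\begin{thm}\label{thm:full}
For every linearly full harmonic map $\phi:S^2\to\CP^n$,
\begin{align*}
 \Ind(\phi)&=2\bigl(kd_k+(n-k)d_{k-1}-k(n-k)\bigr),\\
 \Nul(\phi)&=2\bigl((n-2k+1)d_k+(2k-n+1)d_{k-1}+n+2k(n-k)\bigr).
\end{align*}
\end{thm}

For $N>n$ one more invariant is needed. Write $f=[f_0:\dots:f_n]$ with coprime polynomials $f_i$. Let $\cP_k(f)$ be the set of polynomials $g$ of degree at most $d_0$ for which the $k$th associated curve of $[f_0:\dots:f_n:g]$ still has degree $d_k$. This set is a vector space containing the $f_i$ (Lemma~\ref{lem:polynomials}). Put
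\begin{equation}\label{eq:cpm}
 c_-=\dim\cP_k(f)-(n+1),\qquad c_+=c_-+n-2k+d_{k-1}-d_k .
\end{equation}
Both integers are nonnegative. They play the role that the number of pairs of extra eigenfunctions plays for round spheres \cite{Kotani}.

\begin{thm}\label{thm:extension}
For every nonconstant harmonic map $\phi:S^2\to\CP^N$,
\begin{align*}
 \Ind(\phi)&=2\bigl(kd_k+(N-k)(d_{k-1}-k)-(N-n)c_+\bigr),\\
 \Nul(\phi)&=2(N+1)(d_{k-1}+d_k)+2N-2\Ind(\phi).
\end{align*}
\end{thm}

For the Veronese sequence, $d_j=(j+1)(n-j)$ and $c_\pm=0$. We recover the index $2k(n-k)(N+1)$ and the normal nullity $2((N+1)(n+1)-4)$ of \cite{CH}. This value of the index is the least possible for given $N,n,k$ (Corollary~\ref{cor:lower}). The next theorem answers the question left open in \cite{LW1}.

\begin{thm}\label{thm:integrable}
All Jacobi fields along a nonconstant harmonic map $\phi:S^2\to\CP^N$ are integrable if and only if $n=N$ or $c_+c_-=0$. In particular, they are all integrable when $\phi$ is linearly full. For every $N\ge3$ there is a minimal immersion $S^2\to\CP^N$ with a non-integrable Jacobi field.
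\end{thm}

The method extends to other targets. In round spheres, the upper bound in \eqref{eq:BM} turns out to be always attained.

\begin{thm}\label{thm:sphere}
Let $\phi:S^2\to S^{2m}$ be a linearly full harmonic map of energy $4\pi d$ into the unit sphere. Then
\[
 \Ind(\phi)=(m-1)(4d-m),\qquad \Nul(\phi)=4d+2m^2,
\]
and every Jacobi field along $\phi$ is integrable.
\end{thm}

By Theorem~\ref{thm:AS} below, it follows that the linearly full harmonic two-spheres in $\CP^N$ or in $S^{2m}$ form a smooth manifold whose tangent spaces are the Jacobi kernels. Finally, the relation between index and nullity in Theorem~\ref{thm:extension} is a case of a general identity.

\begin{thm}\label{thm:symmetric}
For every harmonic map $\phi$ from $S^2$ to a compact Riemannian symmetric space $M$,
\[
 2\Ind(\phi)+\Nul(\phi)=\dim M+\frac1{2\pi}\int_{S^2}\tr(\phi^*\Ric_M)\,\dd A .
\]
\end{thm}

Section~\ref{sec:preliminaries} fixes notation and states the results that we quote. Section~\ref{sec:Jacobi} reduces the Hessian to the map $\delta$. The five theorems are proved in Section~\ref{sec:index}, apart from Lemmas~\ref{lem:lifting} and~\ref{lem:loop}, whose proofs occupy Appendix~\ref{app:proofs}.

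\section{Preliminaries}
\label{sec:preliminaries}

In this section, we collect what is needed about subbundles of a trivial bundle, harmonic sequences and the Hessian of the energy.

Let $\E$ be a finite-dimensional Hermitian vector space, with inner product linear in the first variable. Put $\uE=S^2\times\E$, and let $K$ be the canonical bundle of $S^2$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the conformally invariant $L^2$ product and norm on one-forms. Stokes' theorem gives
\begin{equation}\label{eq:Stokes}
 (\partial u,\partial v)=(\db u,\db v),\qquad u,v\in\Gamma(\uE).
\end{equation}
For a smooth subbundle $C\subset\uE$, let $\pi_C$ be the orthogonal projection and $\beta_C=\pi_{C^\perp}\dd|_C$ the second fundamental form. Let $C^\circ\subset\E$ be the space of constant vectors that are everywhere orthogonal to $C$. The Hermitian form
\[
 Q_C(\xi)=\|\pi_C\,\dd\xi\|^2-\|\beta_C\xi\|^2,\qquad \xi\in\Gamma(C),
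\]
belongs to an operator of Laplace type. Its index and nullity over $\C$ are denoted by $\ind Q_C$ and $\nul Q_C$.

We write $\partial C\subset C'$ if the $\partial$-derivative of every section of $C$ takes values in $C'$, and similarly for $\db$. Thus $A\subset\uE$ is holomorphic if $\db A\subset A$. In that case we identify $\uE/A$ with $A^\perp$, equipped with the operator $\pi_{A^\perp}\db$. This bundle is globally generated, so its first cohomology vanishes. Holomorphic sections of its dual are constant covectors annihilating $A$. Riemann--Roch and Serre duality therefore give
\begin{equation}\label{eq:RR}
 \begin{gathered}
 h^0(\uE/A)=\rk A^\perp-\deg A,\qquad h^1(K\otimes\uE/A)=\dim A^\circ,\\
 h^0(K\otimes\uE/A)=-\deg A-\rk A^\perp+\dim A^\circ .
 \end{gathered}
\end{equation}

A \emph{horizontal pair} $(A,B)$ consists of holomorphic subbundles $A\subset B\subset\uE$ with $\partial A\subset B$. Taking orthogonal complements, we obtain
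\begin{equation}\label{eq:complements}
 \partial A^\perp\subset A^\perp,\qquad \partial B^\perp\subset B^\perp,\qquad \db B^\perp\subset A^\perp .
\end{equation}
Let $C=B\ominus A=B\cap A^\perp$. The $(1,0)$-part of $\beta_C$ is $\beta_B|_C$, where $\beta_B$ vanishes on $A$. The $(0,1)$-part is minus the adjoint of $\beta_A$. Hence the Chern--Weil formula $\|\beta_A\|^2=-2\pi\deg A$ for holomorphic subbundles yields
\begin{equation}\label{eq:CW}
 \|\beta_C\|^2=\|\beta_A\|^2+\|\beta_B\|^2=-2\pi(\deg A+\deg B).
\end{equation}

Let $f:S^2\to\mathbb P(V_0)$ be a linearly full holomorphic curve, with $\dim V_0=n+1$. Its osculating bundle $F_j\subset\underline V_0$ is the holomorphic subbundle spanned generically by $f,f',\dots,f^{(j)}$, and $\deg F_j=-d_j$. Put $F_{-1}=0$ and $L_j=F_j\ominus F_{j-1}$. Each $(F_{j-1},F_j)$ is a horizontal pair. Outside a finite set $\Sigma\subset S^2$, the second fundamental forms $L_j\to K\otimes L_{j+1}$, $0\le j<n$, are isomorphisms. The Pl\"ucker formulas \cite[Section~2.4]{GH} imply
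\begin{equation}\label{eq:Plucker}
 d_{j-1}-2d_j+d_{j+1}\le-2,\qquad 0\le j<n .
\end{equation}
We identify a map into a projective space with the corresponding line subbundle.

\begin{thm}[Eells--Wood \cite{EW}]\label{thm:EW}
The linearly full harmonic maps $S^2\to\mathbb P(V_0)$ are exactly the maps $L_k$ above, and $L_k$ determines $f$ and $k$. If $(A,B)$ is any horizontal pair such that $B\ominus A$ has rank one, then $B\ominus A$ is harmonic.
\end{thm}

Now let $M=U/U_0$ be an irreducible symmetric space of compact type, with Cartan decomposition $\mathfrak u=\mathfrak u_0\oplus\mathfrak m$. Give $\mathfrak u$ the invariant inner product that induces the metric. The spaces $\operatorname{Ad}(g)\mathfrak m$ realize $TM$ as a subbundle of $M\times\mathfrak u$. The flat connection splits as $\nabla+\Phi$, where $\nabla$ preserves $TM$ and its complement, and $\Phi(X)=\operatorname{ad}X$ interchanges them. On $TM$, the connection $\nabla$ is the Levi-Civita connection, and $\langle R(\xi,X)X,\xi\rangle=|[X,\xi]|^2$; see \cite[Chapter~1]{BR}. Let $\phi:S^2\to M$ be harmonic and put $C=\phi^*TM\otimes\C$. By the second variation formula, the Hessian of the energy is the restriction of $Q_C$ to real sections. Thus
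\begin{equation}\label{eq:Hessian}
 \Ind(\phi)=\ind Q_C,\qquad \Nul(\phi)=\nul Q_C,\qquad |\beta_C|^2=\tr(\phi^*\Ric_M).
\end{equation}

\begin{thm}[Adams--Simon \cite{AS}; see {\cite[Proposition~1.4]{LW1}}]\label{thm:AS}
Let $\phi$ be a harmonic map between compact real-analytic Riemannian manifolds. All Jacobi fields along $\phi$ are integrable if and only if the harmonic maps $C^{2,\alpha}$-close to $\phi$ form a smooth manifold whose tangent space at $\phi$ is the space of Jacobi fields.
\end{thm}

\section{The Jacobi operator}
\label{sec:Jacobi}

In this section, we determine the index and kernel of $Q_{B\ominus A}$ for an arbitrary horizontal pair. We then show that the Hessian of a harmonic sphere in $\CP^N$ is a form of this kind.

\subsection{Reduction to a finite-dimensional linear map}

Fix a horizontal pair $(A,B)$ in $\uE$, and put $C=B\ominus A$ and
\begin{align*}
 \cH&=H^0(\uE/A)=\{s\in\Gamma(A^\perp):\pi_{A^\perp}\db s=0\},\\
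 \cW&=H^0(K\otimes\uE/B)=\{\omega\in\Omega^{1,0}(B^\perp):\pi_{B^\perp}\dd\omega=0\}.
\end{align*}
Define
\[
 \delta:\cH\longrightarrow\cW,\qquad \delta s=\pi_{B^\perp}\partial s .
\]
Since $\partial A\subset B$, the form $\delta s$ can be computed from any local holomorphic lift of $s$ to $\uE$. It is therefore holomorphic.

\begin{prop}\label{prop:reduction}
One has $\ind Q_C=\rk\delta$, and there is an exact sequence
\begin{equation}\label{eq:exact}
 0\longrightarrow B^\circ\longrightarrow\ker\delta\xrightarrow{\ \pi_C\ }\ker Q_C\longrightarrow\coker\delta\longrightarrow0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:identity}
 2\ind Q_C+\nul Q_C=\rk C-\deg A-\deg B=\rk C+\frac{\|\beta_C\|^2}{2\pi}.
\end{equation}
\end{prop}

\begin{proof}
On $\Gamma(\uE)$ consider the Hermitian form
\begin{align}
 q(u,v)&=(\pi_{A^\perp}\db u,\db v)-(\pi_{B^\perp}\partial u,\partial v)\label{eq:q1}\\
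       &=(\pi_B\partial u,\partial v)-(\pi_A\db u,\db v).\label{eq:q2}
\end{align}
The two expressions agree by \eqref{eq:Stokes}. Let $\mathcal R$ be the radical of $q$. It contains $\Gamma(A)$ by \eqref{eq:q1}, and it contains $\Gamma(B^\perp)$ by \eqref{eq:q2} and \eqref{eq:complements}. For $\xi\in\Gamma(C)$ we have $\db\xi\in\Omega^{0,1}(B)$ and $\partial\xi\in\Omega^{1,0}(A^\perp)$, so adding \eqref{eq:q1} and \eqref{eq:q2} gives $2q(\xi,\xi)=Q_C(\xi)$. Hence $q$ and $Q_C$ have the same index, and
\[
 \mathcal R=\Gamma(A)\oplus\ker Q_C\oplus\Gamma(B^\perp).
\]

The operator $\partial:\Gamma(B^\perp)\to\Omega^{1,0}(B^\perp)$ is elliptic, and the kernel of its adjoint is $\cW$. Thus there is an orthogonal decomposition
\[
 \Omega^{1,0}(B^\perp)=\partial\Gamma(B^\perp)\oplus\cW .
\]
For $u\in\Gamma(\uE)$, let $\rho(u)$ be the $\cW$-component of $\pi_{B^\perp}\partial u$. Then $\rho(u)=\rho(\pi_Cu)$, and $\rho=\delta$ on $\cH$. Let $\cW_0$ be the orthogonal complement of $\im\delta$ in $\cW$.

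\emph{Step 1. If $\rho(u)=0$, then $q(u,u)\ge0$, and equality implies $\pi_Cu\in\pi_C(\ker\delta)$.}
Choose $\eta\in\Gamma(B^\perp)$ with $\pi_{B^\perp}\partial(u+\eta)=0$, and put $s=\pi_{A^\perp}(u+\eta)$. Then $\pi_Cs=\pi_Cu$ and $\pi_{B^\perp}\partial s=0$. Therefore $q(u,u)=q(s,s)=\|\pi_{A^\perp}\db s\|^2$. This is nonnegative, and it vanishes only if $s\in\ker\delta$.

\emph{Step 2. One has $\rho(\mathcal R)=\cW_0$.}
For $s\in\cH$ and any $u$, formula \eqref{eq:q1} gives
\begin{equation}\label{eq:pairing}
 q(u,s)=-(\rho(u),\delta s).
\end{equation}
Hence $\rho(\mathcal R)\subset\cW_0$. Conversely, let $\omega\in\cW_0$. By \eqref{eq:complements}, the two-form $\dd\omega$ takes values in $A^\perp$, and $\dd$ maps $\Omega^{0,1}(A^\perp)$ to $\Omega^2(A^\perp)$. The latter operator is elliptic. By Stokes' theorem, its image consists of the forms $\gamma$ with $\int\langle\gamma,s\rangle=0$ for all $s\in\cH$. Another integration by parts shows that $\int\langle\dd\omega,s\rangle$ is a constant multiple of $(\omega,\partial s)=(\omega,\delta s)=0$. So there is $\omega'\in\Omega^{0,1}(A^\perp)$ with $\dd(\omega+\omega')=0$. Since $S^2$ is simply connected, $\omega+\omega'=\dd u$ for some $u\in\Gamma(\uE)$. Now
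\[
 \pi_B\partial u=\pi_B\omega=0,\qquad \pi_A\db u=\pi_A\omega'=0 .
\]
Thus $u\in\mathcal R$ by \eqref{eq:q2}, and $\rho(u)=\omega$.

\emph{Step 3. The index.}
By \eqref{eq:pairing}, $q(s,s)=-\|\delta s\|^2$ on $\cH$, so $\ind Q_C\ge\rk\delta$. The subspace $\rho^{-1}(\cW_0)$ has codimension $\rk\delta$. It equals $\ker\rho+\mathcal R$ by Step~2, so $q$ is nonnegative on it by Step~1. Hence $\ind Q_C\le\rk\delta$.

\emph{Step 4. The kernel.}
By Step~2, $\rho$ maps $\ker Q_C$ onto $\cW_0\cong\coker\delta$. By Step~1, the kernel of this map lies in $\pi_C(\ker\delta)$. The reverse inclusion holds because $\ker\delta\subset\mathcal R\cap\ker\rho$, by \eqref{eq:pairing}. If $s\in\ker\delta$ and $\pi_Cs=0$, then $s\in\Gamma(B^\perp)$ and $\partial s=\delta s=0$. So $s$ is constant and lies in $B^\circ$. Clearly $B^\circ\subset\ker\delta$, and \eqref{eq:exact} follows.

Finally, the results just proved give
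\begin{align*}
 2\ind Q_C+\nul Q_C&=(\rk\delta+\dim\ker\delta)+(\rk\delta+\dim\coker\delta)-\dim B^\circ\\
 &=\dim\cH+\dim\cW-\dim B^\circ .
\end{align*}
Substituting \eqref{eq:RR} and \eqref{eq:CW} gives \eqref{eq:identity}.
\end{proof}

\subsection{The Jacobi operator of a twistor lift}
\label{subsec:twistor}

Let $V=\C^{N+1}$, and let $\phi:S^2\to\mathbb P(V)$ be harmonic, with line bundle $L$. A \emph{twistor lift} of $\phi$ is an orthogonal splitting $\underline V=F\oplus L\oplus G$ such that $(F,F\oplus L)$ is a horizontal pair. Put
\[
 p=\rk F,\qquad a=-\deg F,\qquad b=-\deg(F\oplus L)=\deg G .
\]
Assign the weights $-1,0,1$ to $F,L,G$. Take $\E=\End(V)$ with the Hilbert--Schmidt product, and let $\g_j\subset\uE$ consist of the endomorphisms that raise weights by $j$. In particular,
\[
 \g_1=\Hom(F,L)\oplus\Hom(L,G),\qquad \g_2=\Hom(F,G).
\]
On $\underline V$, and hence on $\uE$, the operator $\partial$ raises weights by $0$ or $1$, and $\db$ lowers them by $0$ or $1$. Therefore
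\[
 A=\g_{\le0},\qquad B=\g_{\le1}
\]
form a horizontal pair in $\uE$, with $C=\g_1$ and $B^\perp=\g_2$. We call the associated map $\delta:\cH\to\cW$ the map $\delta$ of the lift.

Each vector field along $\phi$ is the velocity of $\exp(t(\xi-\xi^*))L$ for a unique $\xi\in\Gamma(\g_1)$. This is the identification of Section~\ref{sec:preliminaries}, with $\phi^*T\CP^N\otimes\C=\g_1\oplus\g_{-1}$.

\begin{prop}\label{prop:twistor}
The Hessian of the energy at $\xi-\xi^*$ is a fixed positive multiple of $Q_{\g_1}(\xi)$. Consequently,
\begin{equation}\label{eq:twistor}
 \Ind(\phi)=2\rk\delta,\qquad 2\Ind(\phi)+\Nul(\phi)=2(N+1)(a+b)+2N .
\end{equation}
If the fibres of $L\oplus G$ span $V$, or those of $F\oplus L$ do, then $B^\circ=0$ and
\begin{equation}\label{eq:dimW}
 \dim\cW=pb+(N-p)(a-p).
\end{equation}
\end{prop}

\begin{proof}
The form $\partial\xi$ takes values in $\g_1\oplus\g_2$, and $\partial\xi^*$ takes values in $\g_{-1}\oplus\g_0$. Likewise $\db\xi$ and $\db\xi^*$ take values in $\g_0\oplus\g_1$ and $\g_{-2}\oplus\g_{-1}$. So there are no cross terms, and
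\[
 Q_{\g_1\oplus\g_{-1}}(\xi-\xi^*)=Q_{\g_1}(\xi)+Q_{\g_{-1}}(\xi^*)=2Q_{\g_1}(\xi).
\]
This proves the first assertion. Since $\deg L=a-b$, we have
\[
 -\deg A=(p+1)a+(N-p+1)b,\qquad -\deg B=pb+(N-p)a .
\]
The sum is $(N+1)(a+b)$, and $\rk\g_1=N$. Thus \eqref{eq:twistor} follows from Proposition~\ref{prop:reduction}.

An element of $B^\circ$ is a constant endomorphism that vanishes on every fibre of $L\oplus G$ and whose image is orthogonal to every fibre of $F\oplus L$. Under either spanning hypothesis it is zero, and \eqref{eq:RR} gives \eqref{eq:dimW}.
\end{proof}

The map $\delta$ has the following geometric meaning. A smooth variation $(F_t,F_t')$ of the flag $(F,F\oplus L)$ agrees to first order in $t$ with $(1+ts)(F,F\oplus L)$ for a unique section $s=s_1+s_2$ of $\g_1\oplus\g_2$. We call $s$ its velocity. The variation also agrees to first order with the one generated by the unitary maps $\exp(t(s-s^*))$. Hence
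\begin{equation}\label{eq:velocity}
 \text{the line $F_t'\ominus F_t$ has velocity $s_1-s_1^*$.}
\end{equation}
Furthermore, $\dd((1+ts)u)=(1+ts)(\dd u+t(\dd s)u)+O(t^2)$. It follows that $F_t$ and $F_t'$ are holomorphic to first order exactly when $\db s$ takes values in $\g_{\le0}$. Similarly, $\partial F_t\subset F_t'$ to first order exactly when $\pi_{\g_2}\partial s=0$. So $\delta$ is the linearization of the horizontality condition among holomorphic flags.

\section{Index, nullity and Jacobi fields}
\label{sec:index}

We begin with linearly full maps, for which $\delta$ is surjective. The cokernel is then computed for their totally geodesic extensions, and this decides the integrability question. The last subsection deals with other targets.

\subsection{The linearly full case}

A linearly full map $\phi=L_k$ into $\CP^n$ has the twistor lift $F=F_{k-1}$, $G=F_k^\perp$, for which $p=k$, $a=d_{k-1}$ and $b=d_k$. The following lemma is proved in Appendix~\ref{app:proofs}.

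\begin{lem}[Jacobi fields lift]\label{lem:lifting}
If $\phi$ is linearly full and $0<k<n$, then every $\xi\in\ker Q_{\g_1}$ is the $\g_1$-component of an element of $\ker\delta$.
\end{lem}

\begin{cor}\label{cor:surjective}
If $\phi$ is linearly full, then $\delta$ is surjective.
\end{cor}

\begin{proof}
For $k=0$ or $k=n$, we have $\cW=0$. Otherwise the map $\pi_C$ in \eqref{eq:exact} is onto by Lemma~\ref{lem:lifting}, so $\coker\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
By Corollary~\ref{cor:surjective} and Proposition~\ref{prop:twistor},
\[
 \Ind(\phi)=2\dim\cW=2\bigl(kd_k+(n-k)(d_{k-1}-k)\bigr).
\]
The second identity in \eqref{eq:twistor} then gives the nullity.
\end{proof}

\subsection{Totally geodesic extensions}

Write $V=V_0\oplus V_1$ orthogonally, where $\phi=L_k$ is linearly full in $\mathbb P(V_0)$ and $\dim V_1=N-n$. We use two twistor lifts:
\[
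 (+)\quad F=F_{k-1},\qquad\qquad (-)\quad F=F_{k-1}\oplus\underline V_1 .
\]
Both have $a=d_{k-1}$ and $b=d_k$. Since the fibres of $L$ span $V_0$, both have $B^\circ=0$ by Proposition~\ref{prop:twistor}. Define
\begin{equation}\label{eq:deltaplus}
 \delta_+:H^0(F_k^*)\longrightarrow H^0(K\otimes F_{k-1}^*),\qquad
 (\delta_+\sigma)(u)=\dd(\sigma(u))-\sigma(\dd u),
\end{equation}
where $u$ is a local holomorphic section of $F_{k-1}$. This is the map $\delta$ of the horizontal pair formed by the annihilators of $F_k$ and $F_{k-1}$ in $\underline V_0^*$.

\begin{lem}\label{lem:polynomials}
Regard $f=(f_0,\dots,f_n)$ as a meromorphic section of $F_0$. Then $\sigma\mapsto\sigma(f)$ is a linear bijection from $\ker\delta_+$ onto $\cP_k(f)$. If $g=\sigma(f)$ with $\sigma\in\ker\delta_+$, the osculating bundles of $[f:g]$ of orders $k-1$ and $k$ are the graphs of $\sigma$ over $F_{k-1}$ and $F_k$. Moreover, $\dim\coker\delta_+=c_+$.
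\end{lem}

\begin{proof}
For $\sigma\in H^0(F_k^*)$, the function $g=\sigma(f)$ is a polynomial of degree at most $d_0$. By \eqref{eq:deltaplus}, $\delta_+\sigma=0$ is equivalent to
\begin{equation}\label{eq:jets}
 \sigma(f^{(j)})=g^{(j)},\qquad 0\le j\le k .
\end{equation}
In that case $g$ determines $\sigma$, and the osculating bundles are the stated graphs. The graph over $F_k$ is isomorphic to $F_k$, so $g\in\cP_k(f)$.

Conversely, let $g\in\cP_k(f)$. The $k$th osculating bundle of $[f:g]$ projects holomorphically to $F_k$, and the projection is generically invertible. The two bundles have equal degree, so the determinant of the projection has no zeros. The osculating bundle is therefore the graph of some $\sigma\in H^0(F_k^*)$, and $\sigma$ satisfies \eqref{eq:jets}.

Thus $\dim\ker\delta_+=n+1+c_-$. A constant vector lying in every fibre of $F_{k-1}$ is orthogonal to $L$, hence zero. By \eqref{eq:RR}, the source and target of $\delta_+$ have dimensions $k+1+d_k$ and $d_{k-1}-k$. Comparison with \eqref{eq:cpm} gives $\dim\coker\delta_+=c_+$.
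\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
For the lift $(+)$, the map $\delta$ respects the decomposition of $\End(V)$ into the four blocks $\Hom(V_i,V_j)$. The blocks $\End(V_1)$ and $\Hom(V_1,V_0)$ lie in $\g_{\le0}$ and contribute nothing. On $\End(V_0)$ the map is surjective by Corollary~\ref{cor:surjective}. In $\Hom(V_0,V_1)$, the subbundles $\g_{\le0}$ and $\g_{\le1}$ consist of the maps vanishing on $F_k$ and on $F_{k-1}$, respectively. On this block $\delta$ is therefore the sum of $N-n$ copies of $\delta_+$. Hence
\begin{equation}\label{eq:cokerplus}
 \dim\coker\delta=(N-n)c_+\qquad\text{for the lift $(+)$.}
\end{equation}
Both formulas now follow from \eqref{eq:twistor} and \eqref{eq:dimW} with $p=k$.
\end{proof}

By \eqref{eq:twistor}, the rank of $\delta$ is the same for the two lifts. Changing $p$ from $k$ to $k+N-n$ in \eqref{eq:dimW} increases $\dim\cW$ by $(N-n)(d_k-d_{k-1}-n+2k)=(N-n)(c_--c_+)$. Therefore
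\begin{equation}\label{eq:cokerminus}
 \dim\coker\delta=(N-n)c_-\qquad\text{for the lift $(-)$.}
\end{equation}

\begin{cor}[Least index]\label{cor:lower}
One has $\Ind(\phi)\ge2k(n-k)(N+1)$. For $0<k<n$, equality holds if and only if the directrix is a rational normal curve, that is, $d_0=n$.
\end{cor}

\begin{proof}
By \eqref{eq:Plucker}, the sequence $d_j-(j+1)(n-j)$ is concave, and it vanishes at $j=-1$ and $j=n$. So it is nonnegative, and it is either identically zero or positive for all $0\le j<n$. Thus $kd_k+(n-k)(d_{k-1}-k)\ge k(n-k)(n+1)$. For $0<k<n$, equality holds exactly when $d_0=n$.

Put $n'=n+c_-$. A basis of $\cP_k(f)$ defines a linearly full curve in $\CP^{n'}$. By Lemma~\ref{lem:polynomials}, its $k$th osculating bundle is a graph over $F_k$, so $d_k\ge(k+1)(n'-k)$. Hence
\[
 d_{k-1}-k-c_+=d_k-(n'-k)\ge k(n'-k)\ge k(n-k),
\]
with equality throughout if $d_0=n$. Insert the two estimates in Theorem~\ref{thm:extension}.
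\end{proof}

\subsection{Integrability of Jacobi fields}

\begin{lem}\label{lem:integration}
If $\phi$ has a twistor lift for which $B^\circ=0$ and $\delta$ is surjective, then every Jacobi field along $\phi$ is integrable.
\end{lem}

\begin{proof}
Let $Z$ be the manifold of flags $F\subset F'\subset V$ of dimensions $p$ and $p+1$. The lift is a holomorphic map $\psi:S^2\to Z$, and $\psi^*TZ=\uE/A$. The condition $\partial F\subset F'$ says that $\psi$ is tangent to a holomorphic distribution $\mathcal D\subset TZ$, with $\psi^*(TZ/\mathcal D)=\uE/B$.

Since $H^1(\uE/A)=0$, the holomorphic maps $S^2\to Z$ near $\psi$ form a complex manifold $\mathcal U$ with tangent space $\cH$ at $\psi$ \cite[Theorem~II.1.7]{Kollar}. By \eqref{eq:RR}, $H^1(K\otimes\uE/B)=0$. After shrinking $\mathcal U$, the spaces $H^0(K\otimes\chi^*(TZ/\mathcal D))$, $\chi\in\mathcal U$, therefore form a holomorphic vector bundle over $\mathcal U$. The assignment $\chi\mapsto\partial\chi\bmod\mathcal D$ is a holomorphic section of this bundle. It vanishes at $\psi$, and its derivative there is $\delta$, by Section~\ref{subsec:twistor}. By the implicit function theorem, its zero set is smooth near $\psi$, with tangent space $\ker\delta$.

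Let $\xi-\xi^*$ be a Jacobi field. By Proposition~\ref{prop:twistor} and \eqref{eq:exact}, $\xi=s_1$ for some $s\in\ker\delta$. Choose a smooth curve $(F_t,F_t')$ in the zero set with velocity $s$. The maps $F_t'\ominus F_t$ are harmonic by Theorem~\ref{thm:EW}, and their velocity is $\xi-\xi^*$ by \eqref{eq:velocity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integrable}]
Suppose that $n=N$ or $c_+c_-=0$. By \eqref{eq:cokerplus} and \eqref{eq:cokerminus}, one of the lifts $(\pm)$ satisfies the hypotheses of Lemma~\ref{lem:integration}.

Now suppose that $N>n$, $c_+>0$ and $c_->0$. Choose $g=\sigma(f)\in\cP_k(f)$ outside the span of the $f_i$, and let $\phi_t$ be the $k$th Gauss transform of $[f:tg]$ in $\CP^{n+1}\subset\CP^N$. By Lemma~\ref{lem:polynomials}, the osculating bundles of orders $k-1$ and $k$ are the graphs of $t\sigma$. So $\phi_t$ is a smooth family of harmonic maps with $\phi_0=\phi$. Projection identifies these graphs with $F_{k-1}$ and $F_k$ and commutes with $\dd$. It follows from \eqref{eq:deltaplus} that $d_{k-1}$, $d_k$ and $c_+$ do not depend on $t$. For $t\ne0$, however, $n$ is replaced by $n+1$. Theorem~\ref{thm:extension} gives
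\[
 \Nul(\phi_t)=\Nul(\phi)-4c_+<\Nul(\phi),\qquad t\ne0 .
\]
If all Jacobi fields along $\phi$ were integrable, then by Theorem~\ref{thm:AS} the nearby harmonic maps would form a manifold of dimension $\Nul(\phi)$. Its tangent vectors at $\phi_t$ would be Jacobi fields, which is a contradiction.

It remains to give an example. Take $n=2$, $k=1$ and
\[
 f=[1+2z^3:2z+z^4:z^6-4z^3],\qquad g=z^2 .
\]
Put $W(u,v)=(uv'-u'v)/(2(z^3-1))$. Then
\begin{gather*}
 W(f_0,f_1)=z^3-1,\qquad W(f_0,f_2)=3z^2(z^3+2),\qquad W(f_1,f_2)=z^3(z^3+8),\\
 W(f_0,g)=-z,\qquad W(f_1,g)=-z^2,\qquad W(f_2,g)=-2z^4 .
\end{gather*}
The first row consists of coprime polynomials and defines the dual curve, so $d_0=d_1=6$. The second row shows that $g\in\cP_1(f)$. Hence $c_+=c_-\ge1$. The branch points of $\phi=L_1$ are the common singular points of $f$ and its dual. The curve $f$ is immersed away from $z^3=1$ and $z=\infty$, and the first row shows that the dual curve is immersed at these four points. So $\phi$ is a minimal immersion, and it has a non-integrable Jacobi field in $\CP^N$ for every $N\ge3$.
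\end{proof}

\begin{remark}
The curve $[1:z^3:z^6]$ also has $d_0=d_1=6$, but $\cP_1$ is spanned by $1,z^3,z^6$, so $c_\pm=0$. Thus the index of a non-full map is not determined by $N,n,k$ and the degrees, and the term $c_+$ in Theorem~\ref{thm:extension} cannot be eliminated.
\end{remark}

\subsection{Symmetric spaces and round spheres}

A harmonic sphere in a general symmetric space need not have a horizontal twistor lift. Segal's Grassmannian model \cite{Segal} supplies a horizontal pair in a larger trivial bundle, as follows. The proof is in Appendix~\ref{app:proofs}.

\begin{lem}\label{lem:loop}
Let $\phi:S^2\to M$ be a harmonic map into an irreducible symmetric space of compact type, and let $C=\phi^*TM\otimes\C$. There are a horizontal pair $(A,B)$ in some trivial bundle of finite rank and a unitary bundle isomorphism $\Theta:C\to B\ominus A$ such that
\[
 Q_{B\ominus A}(\Theta\xi)=Q_C(\xi),\qquad |\beta_{B\ominus A}|=|\beta_C| .
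\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
Lift $\phi$ to the universal cover of $M$, which is the product of a Euclidean space and irreducible spaces of compact type. Both sides of the identity are additive over the factors. The Euclidean component of $\phi$ is constant, and it contributes its dimension to each side. For an irreducible factor, combine \eqref{eq:Hessian}, Lemma~\ref{lem:loop} and \eqref{eq:identity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
The line bundle $L=\C\phi$ defines a linearly full harmonic map into $\CP^{2m}$, since $\mathbb RP^{2m}$ is totally geodesic. Complex conjugation fixes $L$ and reverses its harmonic sequence. Hence $k=m$, $G=\overline F$ and $d_{m-1}=d_m$. As $|\beta_L|=|\dd\phi|$, formula \eqref{eq:CW} gives $d_m=2d$.

The complex bilinear form on $\C^{2m+1}$ pairs weight $j$ with weight $-j$, so transposition preserves each $\g_j$. It also commutes with $\dd$. Thus $\delta$ is the direct sum of its symmetric and skew-symmetric parts, and both are surjective by Corollary~\ref{cor:surjective}. The skew part is the map $\delta$ of the horizontal pair obtained by intersecting $\g_{\le0}$ and $\g_{\le1}$ with $\mathfrak{so}(2m+1,\C)$, and $B^\circ=0$ for this pair too.

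The vector fields along $\phi$ tangent to $S^{2m}$ are the fields $\xi-\xi^*$ with $\xi\in\Gamma(\g_1)$ skew-symmetric. As in Proposition~\ref{prop:twistor}, their Hessian is a positive multiple of $Q_{\g_1}(\xi)$. The skew part of $\g_2$ is $\Lambda^2G$, which has rank $m(m-1)/2$ and degree $2d(m-1)$. Proposition~\ref{prop:reduction} and \eqref{eq:RR} give
\[
 \Ind(\phi)=2\Bigl(2d(m-1)-\frac{m(m-1)}2\Bigr)=(m-1)(4d-m).
\]
By Theorem~\ref{thm:symmetric}, $2\Ind(\phi)+\Nul(\phi)=2m+4d(2m-1)$, which gives the nullity.

For integrability, repeat the proof of Lemma~\ref{lem:integration} with $Z$ replaced by the manifold $\mathrm{SO}(2m+1)/\mathrm U(m)$ of flags $F\subset\overline F^{\perp}$ with $F$ maximal isotropic. Along the lift, $TZ$ and $TZ/\mathcal D$ are now the skew parts of $\uE/A$ and $\uE/B$, so the linearization is the skew part of $\delta$, which is surjective. The resulting lines $\overline{F_t}^{\perp}\ominus F_t$ are real. They define harmonic maps into $\mathbb RP^{2m}$, which lift to the required family in $S^{2m}$.
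\end{proof}

\appendix
\section{First-order isotropy and extended solutions}
\label{app:proofs}

The first proof below linearizes the isotropy argument of \cite{EW}, in the manner of \cite{LW1}. The second uses Uhlenbeck's finiteness theorem \cite{Uhlenbeck}.

\begin{proof}[Proof of Lemma~\ref{lem:lifting}]
Put $L_t=\exp(t(\xi-\xi^*))L$; in this proof the subscript $t$ always denotes the variation. The velocity is a Jacobi field, so the tension field of $L_t$ is $O(t^2)$. For smooth families, we write $\equiv$ for equality modulo $t^2$. This relation is preserved by differentiation on $S^2$.

In a local coordinate $z$, choose a smooth family $\ell$ of unit sections of $L_t$. Define operators on $V$-valued functions by
\[
 D=\partial_z-\langle\partial_z\ell,\ell\rangle,\qquad
 \overline D=\partial_{\bar z}-\langle\partial_{\bar z}\ell,\ell\rangle .
\]
Their commutator is multiplication by a scalar function, and
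\[
 \partial_z\langle u,v\rangle=\langle Du,v\rangle+\langle u,\overline Dv\rangle,\qquad
 \partial_{\bar z}\langle u,v\rangle=\langle\overline Du,v\rangle+\langle u,Dv\rangle .
\]
The component of $\overline DD\ell$ orthogonal to $\ell$ represents the tension field, up to a nonzero factor. Hence, modulo $t^2$, both $\overline DD\ell$ and $D\overline D\ell$ are multiples of $\ell$. Induction with the commutator gives smooth functions $\mu_{ij},\nu_{ij}$ such that
\begin{equation}\label{eq:recursion}
 \overline DD^i\ell\equiv\sum_{0\le j<i}\mu_{ij}D^j\ell,\qquad
 D\overline D^i\ell\equiv\sum_{0\le j<i}\nu_{ij}\overline D^j\ell,\qquad i\ge1 .
\end{equation}

\emph{Isotropy to first order.}
We claim that
\begin{equation}\label{eq:isotropy}
 h_{ij}:=\langle D^i\ell,\overline D^j\ell\rangle\equiv0\qquad\text{whenever } i+j\ge1 .
\end{equation}
For $i+j=1$ this follows from the definition of $D$ and $\overline D$. Assume it for $1\le i+j\le r$. Since $\partial_zh_{ij}=h_{i+1,j}+h_{i,j+1}$, every $h_{ij}$ with $i+j=r+1$ is congruent to $\pm h_{r1}$. By \eqref{eq:recursion} and the induction hypothesis,
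\[
 \partial_{\bar z}h_{r1}=\langle\overline DD^r\ell,\overline D\ell\rangle+\langle D^r\ell,D\overline D\ell\rangle
 \equiv\sum_{0\le j<r}\mu_{rj}h_{j1}+\overline{\nu_{10}}\,h_{r0}\equiv0 .
\]
The function $h_{r1}$ does not depend on the choice of $\ell$. A change of coordinate alters $h_{r1}\,\dd z^{r+1}$ only by multiples of the $h_{j1}$ with $j<r$. So the Taylor coefficients of $h_{r1}\,\dd z^{r+1}$ of orders $0$ and $1$ in $t$ are global holomorphic sections of $K^{r+1}$. On $S^2$ they vanish, and \eqref{eq:isotropy} follows.

\emph{The lift outside $\Sigma$.}
Because $\phi$ is linearly full, at $t=0$ the vectors $\overline D\ell,\dots,\overline D^k\ell$ form a frame of $F$ on $S^2\setminus\Sigma$, and $D\ell,\dots,D^{n-k}\ell$ form a frame of $G$. Near any point of $S^2\setminus\Sigma$ and for small $t$, these two lists therefore span bundles $F_t$ and $G_t$ with $\underline V=F_t\oplus L_t\oplus G_t$. By \eqref{eq:isotropy}, the sum is orthogonal modulo $t^2$, and $\overline D^{k+1}\ell$ is orthogonal to $L_t\oplus G_t$ modulo $t^2$. Thus $\overline D^{k+1}\ell$ lies in $F_t$ modulo $t^2$. Put $F_t'=F_t\oplus L_t$. Together with \eqref{eq:recursion}, this shows that
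\[
 \db F_t\subset F_t,\qquad \db F_t'\subset F_t',\qquad \partial F_t\subset F_t'
 \qquad\text{modulo } t^2 .
\]
The flag $(F_t,F_t')$ is independent to first order of $\ell$ and $z$, so its velocity $s$ is a section of $\g_1\oplus\g_2$ on all of $S^2\setminus\Sigma$. By Section~\ref{subsec:twistor},
\begin{equation}\label{eq:lifted}
 \pi_{\g_1\oplus\g_2}\db s=0,\qquad \pi_{\g_2}\partial s=0 .
\end{equation}
Since $L_t$ agrees with $F_t'\ominus F_t$ to first order, \eqref{eq:velocity} gives $s_1=\xi$.

\emph{Extension across $\Sigma$.}
The form $\db\xi$ takes values in $\g_{\le1}$. Hence \eqref{eq:lifted} implies
\[
 \pi_{\g_2}\db s_2=0,\qquad \pi_{\g_2}\partial s_2=-\pi_{\g_2}\partial\xi .
\]
As $\xi$ is smooth on $S^2$, the derivative of $s_2$ for the unitary connection $\pi_{\g_2}\dd$ is bounded. Integration along radii shows that $s_2$ is bounded near each point of $\Sigma$. It is also a holomorphic section of $\g_2\cong\uE/B$, so it extends holomorphically to $S^2$. Then $s=\xi+s_2$ is smooth, and \eqref{eq:lifted} holds everywhere by continuity. Thus $s\in\ker\delta$.
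\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loop}]
Let $\E=\mathfrak u\otimes\C$, and pull back the splitting $\dd=\nabla+\Phi$ of Section~\ref{sec:preliminaries}. Write $\Phi=\Phi'+\Phi''$ for the decomposition into types $(1,0)$ and $(0,1)$. The harmonic map equation gives $\dd^\nabla\Phi'=\dd^\nabla\Phi''=0$. So the curvature of
\[
 \dd_\zeta=\nabla+\zeta^{-1}\Phi'+\zeta\Phi'',\qquad \zeta\in\C^*,
\]
does not depend on $\zeta$, and it vanishes because $\dd_1=\dd$. Fix $x_0\in S^2$. There is a unique map $\Theta_\zeta:S^2\to\mathrm{GL}(\E)$ with
\[
 \dd\circ\Theta_\zeta=\Theta_\zeta\circ\dd_\zeta,\qquad \Theta_\zeta(x_0)=\mathrm{Id},
\]
and it is unitary for $|\zeta|=1$. This is the extended solution, normalized at $x_0$, of the harmonic map $\tau=\pi_C-\pi_{C^\perp}$ into $\mathrm U(\E)$. Uhlenbeck's theorem \cite[Section~11]{Uhlenbeck} states that such a normalized extended solution on $S^2$ is a Laurent polynomial in $\zeta$. Choose $r$ so that only the powers $\zeta^{-r},\dots,\zeta^r$ occur in $\Theta$. By unitarity the same holds for $\Theta^{-1}$. Since $\tau\dd_\zeta\tau=\dd_{-\zeta}$, uniqueness gives $\Theta_{-\zeta}=\tau(x_0)\Theta_\zeta\tau$.

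Let $\Lambda$ be the space of $\E$-valued Laurent polynomials $h$ with $h(-\zeta)=\tau(x_0)h(\zeta)$, with the $L^2$ product of the unit circle normalized to total measure one. Put $C_j=C$ for even $j$ and $C_j=C^\perp$ for odd $j$. At each point of $S^2$, the symmetry of $\Theta$ gives an orthogonal decomposition $\Lambda=\bigoplus_{j\in\mathbb Z}\Theta\zeta^jC_j$. For $\xi\in\Gamma(C_j)$,
\begin{equation}\label{eq:loop}
 \dd(\Theta\zeta^j\xi)=\Theta\bigl(\zeta^j\nabla\xi+\zeta^{j-1}\Phi'\xi+\zeta^{j+1}\Phi''\xi\bigr).
\end{equation}
Hence the spaces $W_j=\bigoplus_{i\ge j}\Theta\zeta^iC_i$ satisfy $\db W_j\subset W_j$ and $\partial W_j\subset W_{j-1}$.

Every element of $\Lambda$ involving only powers greater than $r$ lies in $W_1$, and elements of $W_0$ involve no power below $-r$. Let $\E'\subset\Lambda$ be the finite-dimensional subspace involving only the powers $-r,\dots,r$. The orthogonal projections onto $W_1$ and $W_0$ then preserve $\E'$, and they depend smoothly on the point of $S^2$. Their images $A=W_1\cap\E'$ and $B=W_0\cap\E'$ are smooth subbundles of $\underline{\E'}$. They form a horizontal pair, and $B\ominus A=\Theta C$. Finally, \eqref{eq:loop} with $j=0$ shows that
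\[
 \pi_{\Theta C}\,\dd(\Theta\xi)=\Theta\nabla\xi,\qquad
 |\beta_{\Theta C}\Theta\xi|^2=|\Phi'\xi|^2+|\Phi''\xi|^2=|\beta_C\xi|^2 .
\]
Both assertions of the lemma follow.
\end{proof}

\end{document}
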